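\documentclass[11pt,oneside,a4paper,reqno]{amsart}
\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\setlist[enumerate]{leftmargin=*,label=\arabic*.}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\ks}{\kappa^{\mathrm{site}}}
\newcommand{\Qs}{\mathcal{Q}^{\mathrm{site}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Var}{Var}

\title[Optimal bounds for minimal vertex cutsets]{Optimal Bounds for Minimal Vertex Cutsets and an Explicit Gap at 1 for Site Percolation}
\author{Claude}
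\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bassil showed that if a random walk with degree-dependent conductances escapes from every vertex with probability at least $\varepsilon$, then at most $K(\varepsilon)^n$ minimal vertex cutsets of size $n$ surround any vertex. His $K(\varepsilon)$ is superexponential in $1/\varepsilon$. We prove that the optimal order of $K(\varepsilon)$ is $\varepsilon^{-2}$. We also replace transience by a much weaker nonlinear capacity condition, and show that an integral test decides exactly which such conditions suffice.

As consequences, isoperimetric dimension greater than $1$ for the weighted edge boundary gives an exponential bound, and site percolation on every vertex-transitive graph has $p_c=1$ or $p_c\le 1-10^{-15}$. In contrast, no sublinear isoperimetric inequality for the vertex boundary implies $p_c<1$ when degrees are unbounded.
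\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Throughout, the graph $G=(V,E)$ is infinite, connected and locally finite, and its degrees need not be bounded. We call $\Pi\subset V\setminus\{v\}$ a \textit{vertex cutset} from $v$ to $\infty$ if deleting $\Pi$ leaves $v$ in a finite component. Following Bassil \cite{Bas}, we write $\Qs_n(v)$ for the family of inclusion-minimal such cutsets with $n$ vertices, and set
\[
\ks(G):=\sup_{v\in V}\,\sup_{n\ge1}|\Qs_n(v)|^{1/n}.
\]
An upper bound on $\ks(G)$ keeps the critical parameter $p_c$ of Bernoulli site percolation away from $1$, by the Peierls argument (Lemma~\ref{peierls}).

Conductances $c:E\to[0,\infty)$ will be called \textit{admissible} if $\pi(x):=\sum_{y\sim x}c(x,y)\le1$ for all $x$. The example used in \cite{Bas} is
\[
c_{\deg}(x,y):=1/\max(\deg(x),\deg(y)).
\]
A \textit{gauge} is a function $\Phi(s)=s\,a(s)$ with $a:[0,1]\to[0,1]$ non-decreasing. The associated energy and capacity are
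\[
\cE_\Phi(f):=\sum_{\{x,y\}\in E}c(x,y)\,\Phi(|f(x)-f(y)|),\qquad \cC_\Phi(v):=\inf_f\cE_\Phi(f),
\]
where the infimum runs over \textit{test functions} at $v$, meaning finitely supported $f:V\to[0,1]$ with $f(v)=1$. For $\Phi(s)=s^\gamma$ we write $\cE_\gamma$ and $\cC_\gamma$. Finally, put
\[
I(r):=\int_0^r\frac{\Phi(s)}{s^2}\,ds .
\]

\begin{theorem}\label{main}
Let $\Phi$ be a gauge with $I(1)<\infty$, let $\varepsilon\in(0,1]$, and choose $r\in(0,1]$ with $I(r)\le\varepsilon/100$. If $G$ carries admissible conductances such that $\cC_\Phi(v)\ge\varepsilon$ for all $v\in V$, then
\[
\ks(G)\le\frac{4000}{\varepsilon r}.
\]
In particular, if $\gamma\in(1,2]$ and $\cC_\gamma(v)\ge\varepsilon$ for all $v\in V$, then
\begin{equation}\label{power}
\ks(G)\le 4000\Big(\frac{100}{\gamma-1}\Big)^{1/(\gamma-1)}\varepsilon^{-\gamma/(\gamma-1)}.
\end{equation}
\end{theorem}

By the Dirichlet principle, $\cC_2(v)$ is the effective conductance from $v$ to $\infty$. This equals the escape probability of the lazy walk that steps from $x$ to $y$ with probability $c(x,y)$. Thus \cite[Theorem~1.1]{Bas} concerns the case $\gamma=2$ and $c=c_{\deg}$. It is proved with the Gaussian Free Field, and gives a bound on $\ks(G)$ whose \textit{logarithm} has order $\varepsilon^{-3/2}\log(1/\varepsilon)$. Under the same assumption, \eqref{power} gives
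\[
\ks(G)\le4\cdot10^5\,\varepsilon^{-2},
\]
which is optimal up to the constant by Theorem~\ref{sharp} below. Every $\gamma<2$ gives a weaker assumption, and one may go as far as $\Phi(s)=s/\log^{\alpha}(e/s)$ with $\alpha>1$.

For edge cutsets, Easo, Severo and Tassion \cite{EST} obtained an exponential bound from uniform transience. A recent AI-generated proof, based on Karger's contraction algorithm and described in \cite[Section~1.3]{HST}, obtains one from isoperimetric dimension greater than $1$. Hartarsky, Severo and Teixeira \cite{HST} developed that method into a theorem on weighted bond percolation. Vertex cutsets behave differently: neither uniform transience of simple random walk nor uniform site percolation implies $\ks(G)<\infty$ \cite{BasC}. To our knowledge, for $\gamma<2$ even the consequence $p_c<1$ of Theorem~\ref{main} is new, including for graphs of bounded degree.

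Our proof picks a cutset uniformly at random and identifies it by yes/no questions. The capacity assumption forces certain martingales to move whenever we ask a question with two roughly equally likely answers, and this limits the number of such questions. The argument is related in spirit to the bounds of Herbster and Pontil \cite{HP} in online learning, which control prediction mistakes by cut size times effective resistance.

The freedom to choose both the gauge and the conductances leads to our first corollary.

\begin{corollary}[An explicit gap at 1]\label{gap}
If $G$ is vertex-transitive, then either $p_c=1$, or
\[
\ks(G)\le3\cdot10^{14}\qquad\text{and}\qquad p_c\le1-10^{-15}.
\]
\end{corollary}

Panagiotis and Severo \cite{PS} proved that a gap exists for Cayley graphs, and Lyons, Mann, Tessera and Tointon \cite{LMTT} showed that it is at least $\exp\{-\exp\{17\exp\{100\cdot8^{100}\}\}\}$. For vertex-transitive graphs, a gap of unspecified size was obtained in \cite{Bas} and \cite{HST}. These results rest on the structure theory of polynomial growth, which our proof does not use. The universal bound on $\ks$ was obtained in \cite{Bas} only for transient graphs.

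For positive conductances, let $\mathrm{Dim}(G;c)$ be the supremum of those $d\ge1$ for which there is $\beta>0$ with $|\partial^EK|_c\ge\beta|K|_\pi^{(d-1)/d}$ for all finite $K$ (see Section~\ref{sec:background} for the notation). The next corollary lowers the threshold $2$ of \cite[Corollary~1.3]{Bas} to $1$, which is best possible because $\ks(\mathbb Z)=\infty$.

\begin{corollary}\label{dim}
Let $\psi:\mathbb N\to(0,\infty)$ be non-decreasing with $\sum_{j\ge0}1/\psi(2^j)<\infty$. There exists $M(\psi)<\infty$ such that, if $c$ is admissible and $|\partial^EK|_c\ge\psi(|K|)$ for all finite non-empty $K\subset V$, then $\ks(G)\le M(\psi)$. In particular, for positive admissible conductances,
\[
\mathrm{Dim}(G;c)>1\implies\ks(G)<\infty.
\]
\end{corollary}

This summability condition is the one appearing in \cite[Theorem~1.1]{HST}. What is new here is the count of vertex cutsets.

Our last theorem shows that neither the order of the bound nor the integral test in Theorem~\ref{main} can be improved, and that vertex isoperimetry cannot replace the conductances. It also gives a partial converse.

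\begin{theorem}\label{sharp}\leavevmode
\begin{enumerate}
\item For all $\gamma\in(1,2]$ and $0<\varepsilon\le1/1600$, there is a graph with $\inf_v\cC_\gamma(v)\ge\varepsilon$ for the conductances $c_{\deg}$, and with $\ks(G)\ge(6400\,\varepsilon)^{-\gamma/(\gamma-1)}$.
\item For every gauge with $I(1)=\infty$, there is a graph with admissible conductances such that $\inf_v\cC_\Phi(v)>0$, but $p_c=1$ and $\ks(G)=\infty$.
\item For every $\psi:\mathbb N\to(0,\infty)$ with $\psi(k)/k\to0$, there is a graph such that $|\partial^VK|\ge\psi(|K|)$ for all finite non-empty $K\subset V$, but $p_c=1$ and $\ks(G)=\infty$.
\item If $G$ has bounded degree and $\ks(G)<\infty$, then $\inf_v\cC_\Phi(v)>0$ for $\Phi(s)=s/\log(e/s)$ and the conductances $c_{\deg}$.
\end{enumerate}
\end{theorem}

Benjamini and Schramm \cite[Question~2]{BS} asked whether isoperimetric dimension greater than $1$ implies $p_c<1$. By part 3, the answer is negative for site percolation and vertex boundaries if no degree bound is imposed, even in infinite dimension. A linear inequality does suffice \cite[Theorem~2]{BS}.

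For bounded degrees, uniformly positive capacity in the gauge $s/\log^\alpha(e/s)$ is therefore sufficient for $\ks(G)<\infty$ when $\alpha>1$, and necessary when $\alpha=1$. We do not obtain a single condition that is both, and we have not optimised the numerical constants.

\section{Background, definitions and notation}\label{sec:background}

\subsection*{Boundaries and gradients}
For $K\subset V$, the set $\partial^VK$ consists of the vertices outside $K$ with a neighbour in $K$, and $\partial^EK$ consists of the edges with exactly one endpoint in $K$. We put $|\partial^EK|_c:=\sum_{e\in\partial^EK}c(e)$ and $|K|_\pi:=\sum_{x\in K}\pi(x)$. The graph induced by $V\setminus F$ is denoted $G\setminus F$. Each edge $e=\{x,y\}$ is given an arbitrary orientation, and $\nabla f(e):=f(x)-f(y)$.

\subsection*{Gauges}
Since $a$ is non-decreasing, any $s_i\ge0$ with $\sum_is_i\le s\le1$ satisfy
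\begin{equation}\label{super}
\sum_i\Phi(s_i)\le\Phi(s).
\end{equation}

\subsection*{Entropy}
Logarithms are natural unless a base is shown. A Bernoulli variable of mean $\rho$ has Shannon entropy at most $\min\{\log2,\ \rho\log(e/\rho)\}$.

\subsection*{Unimodularity}
We use the following facts from \cite[Section~8.2]{LP}. Let $G$ be vertex-transitive, let $\Gamma:=\mathrm{Aut}(G)$, and let $\Gamma_x$ be the stabiliser of $x$. The $\Gamma$-invariant function $\delta(x,y):=|\Gamma_xy|/|\Gamma_yx|$ satisfies $\delta(x,y)\delta(y,z)=\delta(x,z)$. The graph is \textit{unimodular} if $\delta\equiv1$. In that case the mass-transport principle holds: $\sum_xm(x,z)=\sum_xm(z,x)$ for all $z$ and all $m:V^2\to[0,\infty]$ invariant under the diagonal action of $\Gamma$.

\section{Preliminaries}

We begin with the classical Peierls bound.

\begin{lemma}\label{peierls}
If $\ks(G)\le M<\infty$, then $p_c\le1-1/(2M)$. Hence $p_c=1$ implies $\ks(G)=\infty$.
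\end{lemma}

\begin{proof}
If $v$ is open and its cluster is finite, then some minimal vertex cutset from $v$ to $\infty$ is closed. Given that $v$ is open, this has probability at most $\sum_{n\ge1}M^n(1-p)^n$, which is less than $1$ when $M(1-p)<1/2$.
\end{proof}

Next come two standard estimates on the quadratic variation of a martingale.

\begin{lemma}\label{mart}
Let $(M_t)_{t\ge0}$ be a martingale for a filtration $(\cF_t)$ on a finite probability space, with final value $M_\infty$. Write $\sigma_t^2:=\Var(M_{t+1}\mid\cF_t)$.
\begin{enumerate}
\item If $M$ takes values in $[0,1]$ and $\tau\le\infty$ is a stopping time, then $\EE\sum_{t\ge\tau}\sigma_t^2\le\frac14\PP(\tau<\infty)$.
\item If $B_t\in\cF_t$ are events such that $|M_{t+1}|\le\ell$ on $B_t$, then $\EE\sum_t\mathbf 1_{B_t}\sigma_t^2\le2\ell\,\EE|M_\infty|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By orthogonality of increments, the first expectation is $\EE[\mathbf 1_{\{\tau<\infty\}}\Var(M_\infty\mid\cF_\tau)]$, and a $[0,1]$-valued variable has variance at most $1/4$.

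For the second, let $H(z):=z^2$ for $|z|\le\ell$ and $H(z):=2\ell|z|-\ell^2$ otherwise. As $H$ is convex, $\EE[H(M_{t+1})\mid\cF_t]-H(M_t)$ is always non-negative, and on $B_t$ it equals $\sigma_t^2$. Take expectations, sum over $t$, and use $0\le H(z)\le2\ell|z|$.
\end{proof}

The capacity assumption enters only through the following lemma, a truncation argument in the style of Maz'ya. Slicing a function into $N$ test functions gains a factor $1/N$ on the edges that meet a given set $F$. This gain is what makes our final bound polynomial.

\begin{lemma}\label{slice}
Suppose that $\cC_\Phi(v)\ge\varepsilon$ for all $v$. Let $N\in\mathbb N$ and $F\subset V$. Let $g:V\to[0,1]$ be finitely supported, vanish on $F$, and satisfy $|\nabla g(e)|\le1/(10N)$ on every edge of $G\setminus F$. If $g$ takes both values $0$ and $1$ on some component of $G\setminus F$, then
\[
\varepsilon\le5\sum_{e\in E(G\setminus F)}c(e)\,|\nabla g(e)|\;a\big(5N|\nabla g(e)|\big)+\frac2N\sum_{x\in F}\sum_{y\sim x}c(x,y)\,g(y).
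\]
\end{lemma}

\begin{proof}
Divide $[1/2,1]$ into $N$ intervals of length $1/(2N)$. Let $\chi_j$ be the continuous function which vanishes outside the $j$th interval, equals $1$ on its middle fifth, and is linear on the two remaining pieces. Its slopes there are $\pm5N$. Put $f_j:=\chi_j\circ g$.

Along some path, $g$ goes from $0$ to $1$ in steps of at most $1/(10N)$, so it visits every middle fifth. Each $f_j$ is thus a test function at some vertex, and $N\varepsilon\le\sum_j\cE_\Phi(f_j)$.

For an edge $e$ of $G\setminus F$ we have $\sum_j|\nabla f_j(e)|\le5N|\nabla g(e)|\le1$. Hence $\sum_j\Phi(|\nabla f_j(e)|)\le\Phi(5N|\nabla g(e)|)$ by \eqref{super}. For an edge $e=\{x,y\}$ with $x\in F$, every $f_j(x)$ is zero. At most one $f_j(y)$ is non-zero, and only if $g(y)>1/2$. Hence $\sum_j\Phi(|\nabla f_j(e)|)\le2g(y)$. Summing against $c(e)$ and dividing by $N$ gives the result.
\end{proof}

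\section{Identifying a random cutset with few questions}\label{sec:questions}

In this section we work under the assumptions of Theorem~\ref{main}, and set
\[
N:=\lceil2/\varepsilon\rceil,\qquad\eta:=\frac{r}{100N}.
\]
Fix $o\in V$, $n\ge1$ and a finite non-empty family $\mathcal Q\subseteq\Qs_n(o)$. Let $\Pi$ be a uniformly random element of $\mathcal Q$, and let $A$ be the component of $o$ in $G\setminus\Pi$.

We ask a sequence of questions about $\Pi$. Let $\cF_t$ be generated by the first $t$ answers, and call the members of $\mathcal Q$ consistent with these answers the \textit{candidates} at time $t$. Consider the martingales
\[
u_t(x):=\PP(x\in A\mid\cF_t),\qquad m_t(x):=\PP(x\in\Pi\mid\cF_t),\qquad\mu_t(e):=\PP(e\in\partial^EA\mid\cF_t).
\]
They vanish outside a fixed finite set of vertices and edges. Let $F_t:=\{x:m_t(x)=1\}$ be the part of $\Pi$ known at time $t$. Every edge of $\partial^EA$ has an endpoint in $\Pi$, and $c$ is admissible. So, for $e=\{x,y\}$,
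\begin{equation}\label{basic}
|\nabla u_t(e)|\le\mu_t(e)\le m_t(x)+m_t(y),\qquad\text{and}\qquad\sum_{e\in E}c(e)\mu_0(e)\le n.
\end{equation}

If only one candidate is left at time $t$, we stop and keep the filtration constant from then on. Otherwise we proceed as follows, breaking ties by a fixed ordering of $V$.
\begin{enumerate}
\item If some $x$ has $\eta\le m_t(x)<1$, ask the \textit{boundary question} `is $x\in\Pi$?'
\item If not, choose $v$ with $u_t(v)\in[2/5,3/5]$ and ask the \textit{interior question} `is $v\in A$?'
\end{enumerate}
We check that such a $v$ exists. In the second case, \eqref{basic} gives
\begin{equation}\label{light}
|\nabla u_t(e)|\le\mu_t(e)<2\eta\qquad\text{for every edge $e$ of }G\setminus F_t.
\end{equation}
There are at least two candidates, so $F_t$ is a proper subset of a minimal cutset. The component of $o$ in $G\setminus F_t$ is therefore infinite. Along a path in this component, $u_t$ goes from $1$ to $0$ in steps smaller than $2\eta\le1/5$, and so it visits $[2/5,3/5]$.

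Both answers to each question have positive probability. Each answer thus removes a candidate, and the procedure determines $\Pi$ in fewer than $|\mathcal Q|$ steps. Let $\cT$ be the set of times at which an interior question is asked, and note that $\{t\in\cT\}\in\cF_t$.

\begin{proposition}\label{few}
We have $\EE|\cT|\le2n$.
\end{proposition}

\begin{proof}
Suppose that $t\in\cT$ and that the question concerns $v$. Let $u^+,\mu^+$ be the values of $u_{t+1},\mu_{t+1}$ if the answer is yes, and $u^-,\mu^-$ their values if it is no. Define the $\cF_t$-measurable functions
\[
w_t:=u^+-u^-,\qquad g_t:=w_t^2 .
\]
The probability $\rho:=u_t(v)$ of a yes satisfies $\rho(1-\rho)\ge6/25$, so
\begin{equation}\label{var}
g_t(x)\le\tfrac{25}6\Var(u_{t+1}(x)\mid\cF_t),\qquad|\nabla w_t(e)|^2\le\tfrac{25}6\Var(\nabla u_{t+1}(e)\mid\cF_t).
\end{equation}
Moreover $\mu_t=\rho\mu^++(1-\rho)\mu^-$ and $|w_t|\le1$. By \eqref{basic},
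\begin{equation}\label{jump}
\mu^+(e)+\mu^-(e)\le\tfrac52\mu_t(e),\qquad|\nabla g_t(e)|\le2|\nabla w_t(e)|\le5\mu_t(e).
\end{equation}

The function $g_t$ vanishes on $F_t\cup\{o\}$ and equals $1$ at $v$. Since $u_t(v)>0$, the vertices $o$ and $v$ lie in the same component of $G\setminus F_t$. On edges of $G\setminus F_t$, \eqref{light} and \eqref{jump} give $|\nabla g_t|\le10\eta\le1/(10N)$. So Lemma~\ref{slice} applies to $g_t$ and $F_t$. Summing over $t\in\cT$ yields
\begin{equation}\label{split}
\varepsilon\,\EE|\cT|\le5S_1+\frac2NS_2,
\end{equation}
where
\begin{align*}
S_1&:=\EE\sum_{t\in\cT}\ \sum_{e\in E(G\setminus F_t)}c(e)\,|\nabla g_t(e)|\;a\big(5N|\nabla g_t(e)|\big),\\
S_2&:=\EE\sum_{t\in\cT}\ \sum_{x\in F_t}\sum_{y\sim x}c(x,y)\,g_t(y).
\end{align*}

We first bound $S_2$. By \eqref{var} and the first part of Lemma~\ref{mart}, every vertex $y$ and stopping time $\tau$ satisfy
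\begin{equation}\label{qv}
\EE\sum_{t\in\cT,\ t\ge\tau}g_t(y)\le\tfrac{25}{24}\,\PP(\tau<\infty).
\end{equation}
The stopping time $\inf\{t:x\in F_t\}$ is finite exactly when $x\in\Pi$. Hence
\begin{equation}\label{S2}
S_2\le\tfrac{25}{24}\sum_x\pi(x)\,\PP(x\in\Pi)\le\tfrac{25}{24}\,n.
\end{equation}

To bound $S_1$, fix an edge $e=\{x,y\}$ and $s>0$, and let $\cT(e,s):=\{t\in\cT:s<\mu_t(e)\le2s\}$. We claim that
\begin{equation}\label{scale}
\EE\sum_{t\in\cT(e,s)}|\nabla g_t(e)|\le13.2\,\mu_0(e).
\end{equation}
For $t\in\cT(e,s)$, \eqref{basic} and \eqref{jump} give $|\nabla u_{t+1}(e)|\le5s$. Also $\EE|\nabla u_\infty(e)|=\mu_0(e)$, since $u_\infty=\mathbf 1_A$. By \eqref{var} and the second part of Lemma~\ref{mart},
\[
\EE\sum_{t\in\cT(e,s)}\big(w_t(x)-w_t(y)\big)^2\le\tfrac{25}6\cdot10s\,\mu_0(e).
\]
On the other hand, all times in $\cT(e,s)$ are at least $\tau:=\inf\{t:\mu_t(e)>s\}$, and Doob's maximal inequality gives $\PP(\tau<\infty)\le\mu_0(e)/s$. By \eqref{qv},
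\[
\EE\sum_{t\in\cT(e,s)}\big(w_t(x)+w_t(y)\big)^2\le2\,\EE\sum_{t\in\cT,\ t\ge\tau}\big(g_t(x)+g_t(y)\big)\le\tfrac{25}6\cdot\frac{\mu_0(e)}s.
\]
Since $g_t(x)-g_t(y)=(w_t(x)-w_t(y))(w_t(x)+w_t(y))$ and $\frac{25}6\sqrt{10}<13.2$, the Cauchy--Schwarz inequality proves \eqref{scale}.

Now consider a non-zero term of $S_1$. By \eqref{light} and \eqref{jump} it has $0<\mu_t(e)<2\eta$, so $t\in\cT(e,2^{-i}\eta)$ for some $i\ge0$. For this $i$, \eqref{jump} gives $5N|\nabla g_t(e)|\le50N2^{-i}\eta=2^{-i-1}r$. Using \eqref{scale}, then \eqref{basic} and the monotonicity of $a$, we get
\[
S_1\le13.2\sum_{e}c(e)\mu_0(e)\sum_{i\ge0}a(2^{-i-1}r)\le\frac{13.2\,n}{\log2}\int_0^r\frac{a(s)}s\,ds=\frac{13.2\,n\,I(r)}{\log2}.
\]
Insert this and \eqref{S2} into \eqref{split}. As $I(r)\le\varepsilon/100$ and $2/N\le\varepsilon$,
\[
\EE|\cT|\le\Big(\frac{0.66}{\log2}+\frac{25}{24}\Big)n\le2n.\qedhere
\]
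\end{proof}

\section{Proof of Theorem~\ref{main}}

We keep the setting of Section~\ref{sec:questions}. The cutset $\Pi$ and the sequence of answers determine each other. By the chain rule for entropy, $\log|\mathcal Q|$ is the expected sum of the conditional entropies of the successive answers.

An interior question contributes at most $\log2$. A boundary question about $x$ at time $t$ contributes at most $m_t(x)\log(e/\eta)$, and $m_t(x)$ is the conditional probability that its answer is yes. So the boundary questions together contribute at most $\log(e/\eta)$ times the expected number of them answered yes. Each such answer adds a new vertex of $\Pi$ to $F_t$, so there are at most $n$ of them. By Proposition~\ref{few},
\[
\log|\mathcal Q|\le n\log(e/\eta)+2n\log2.
\]
Since $N\le3/\varepsilon$, this gives
\[
|\mathcal Q|^{1/n}\le\frac{4e}\eta=\frac{400eN}r\le\frac{4000}{\varepsilon r}.
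\]
The vertex $o$, the integer $n$ and the finite family $\mathcal Q\subseteq\Qs_n(o)$ were arbitrary, so the first bound follows. For $\Phi(s)=s^\gamma$ we have $I(r)=r^{\gamma-1}/(\gamma-1)$, and the choice $r=((\gamma-1)\varepsilon/100)^{1/(\gamma-1)}$ gives \eqref{power}. \qed

\section{Proof of Corollary~\ref{gap} - The Explicit Gap at 1}

Let $G$ be vertex-transitive, and write $b_R:=|B(v,R)|$ for the volume of a ball of radius $R$. The following lemma is a consequence of the work of DeVos and Mohar \cite{DM}. We include a short proof by uncrossing, which is also their main tool.

\begin{lemma}\label{growth}
Either $p_c=1$, or $b_R\ge R^2/2$ for all $R\in\mathbb N$.
\end{lemma}

\begin{proof}
Let $\lambda(R)$ be the minimum of $|\partial^VS|$ over finite sets $S\supseteq B(v,R)$. It is a positive integer, non-decreasing in $R$ and independent of $v$. If $\lambda$ is strictly increasing, then $b_{R+1}-b_R\ge\lambda(R)\ge R+1$, and the volume bound follows.

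Suppose instead that $\lambda(R)=\lambda(R-1)$ for some $R\ge1$. List $V$ as $v_0,v_1,\ldots$ so that each $v_i$ with $i\ge1$ has an earlier neighbour. Choose minimisers $S_i\supseteq B(v_i,R)$ and put $U_i:=S_0\cup\dots\cup S_i$. Then $U_{i-1}\cap S_i\supseteq B(v_i,R-1)$. The function $S\mapsto|\partial^VS|=|S\cup\partial^VS|-|S|$ is submodular, so
\[
|\partial^VU_i|\le|\partial^VU_{i-1}|+\lambda(R)-\lambda(R-1)=|\partial^VU_{i-1}|.
\]
The finite sets $U_i$ exhaust $V$, so their boundaries include infinitely many disjoint cutsets from $v_0$ to $\infty$, each of size at most $\lambda(R)$. For any $p<1$, one of these is almost surely closed. Thus $p_c=1$.
\end{proof}

\begin{proposition}\label{transcap}
If $b_R\ge R^2/2$ for all $R$, then $G$ carries admissible conductances with $\cC_{3/2}(v)\ge1/120$ for all $v$.
\end{proposition}

\begin{proof}
Let $f$ be a test function at $v$. Suppose first that $G$ is unimodular. We use the averaging argument of Coulhon and Saloff-Coste \cite{CS}, with conductances chosen to fit it. Let $\Upsilon_{xy}$ be a uniformly random geodesic from $x$ to $y$, and define
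\[
c_R(e):=\frac1{2Rb_R}\sum_{x\in V}\sum_{y\in B(x,R)}\PP(e\in\Upsilon_{xy}).
\]
Let $m(x,z)$ be the contribution of $x$ to $\sum_{e\ni z}c_R(e)$. Each of the geodesics has at most $R$ edges, so $\sum_zm(x,z)\le1$. By the mass-transport principle, $c_R$ is admissible.

Let $P_Rf(x)$ be the average of $f$ over $B(x,R)$, and let $\cE^{(R)}$ be the energy $\cE_{3/2}(f)$ for the conductances $c_R$. By Jensen's inequality,
\begin{equation}\label{poinc}
\sum_x|f(x)-P_Rf(x)|^{3/2}\le\frac{R^{1/2}}{b_R}\sum_x\sum_{y\in B(x,R)}\EE\sum_{e\in\Upsilon_{xy}}|\nabla f(e)|^{3/2}=2R^{3/2}\cE^{(R)}.
\end{equation}
Define stochastic matrices by $Q_0:=\mathrm{Id}$ and $Q_j:=Q_{j-1}P_{4^j}$. The entries of $Q_j$ are at most $M_j$, where $M_0:=1$ and $M_j:=2\cdot16^{-j}$ for $j\ge1$. In particular $Q_jf(v)\to0$. Telescoping, and then using Jensen's inequality and \eqref{poinc}, we obtain
\[
1=\sum_{j\ge1}Q_{j-1}(f-P_{4^j}f)(v)\le\sum_{j\ge1}\alpha_j\big(2\cE^{(4^j)}\big)^{2/3},\qquad\alpha_j:=4^jM_{j-1}^{2/3}.
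\]
Here $\Lambda:=\sum_j\alpha_j=4+2^{8/3}/(4^{1/3}-1)<15$. The conductances $c:=\Lambda^{-1}\sum_j\alpha_jc_{4^j}$ are admissible and do not depend on $f$ or $v$. For these, concavity gives $1\le\Lambda(2\cE_{3/2}(f))^{2/3}$. Hence $\cE_{3/2}(f)\ge\frac12\,15^{-3/2}>1/120$.

Suppose now that $G$ is not unimodular. Then some adjacent pair has $\delta>1$. Let $O$ be its $\Gamma$-orbit, viewed as a set of directed edges. In $O$, every vertex has the same out-degree $d^+$ and the same in-degree $d^-$, and $\delta=d^+/d^->1$ on $O$. Give conductance $1/(2d^+)$ to the edges underlying $O$, and $0$ to all others. This is admissible.

Let $(Y_j)_{j\ge0}$ start at $v$ and follow uniformly chosen outgoing edges of $O$. By induction, $\PP(Y_j=x)\le(d^-/d^+)^{j-1}/d^+$ for $j\ge1$. The $Y_j$ have disjoint supports, because $\delta(v,Y_j)=(d^+/d^-)^j$. So $h(x):=\sum_j\PP(Y_j=x)$ satisfies
\[
\sum_xh(x)^2\le\sum_{j\ge0}\max_x\PP(Y_j=x)\le1+\frac1{d^+-d^-}\le2.
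\]
The walk eventually leaves the support of $f$. By the Cauchy--Schwarz inequality,
\[
1\le\sum_{(x,y)\in O}\frac{h(x)}{d^+}|f(x)-f(y)|\le\Big(\sum_xh(x)^2\Big)^{1/2}\big(2\cE_2(f)\big)^{1/2}.
\]
Thus $\cE_{3/2}(f)\ge\cE_2(f)\ge1/4$.
\end{proof}

If $p_c<1$, then Lemma~\ref{growth}, Proposition~\ref{transcap} and \eqref{power} with $\gamma=3/2$ give
\[
\ks(G)\le4000\cdot200^2\cdot120^3<3\cdot10^{14}.
\]
Lemma~\ref{peierls} now gives $p_c\le1-10^{-15}$. \qed

\section{Proof of Corollary~\ref{dim}}

Let $\Phi$ be the gauge with $a(0):=0$ and $a(s):=\psi(1)/\psi(\lceil1/(2\sqrt s)\rceil)$ for $s>0$. Then $a(1/(4k^2))=\psi(1)/\psi(k)$ for $k\in\mathbb N$, and $I(1)\le\log4\,\sum_{j\ge0}a(4^{-j})<\infty$.

Let $f$ be a test function. List the vertices so that $1=f(v_1)\ge f(v_2)\ge\cdots$, and put $K_k:=\{v_1,\dots,v_k\}$ and $t_k:=f(v_k)-f(v_{k+1})$. Then $\sum_kt_k=1$, and $|\nabla f(e)|$ is the sum of the $t_k$ over those $k$ with $e\in\partial^EK_k$. By \eqref{super},
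\[
\cE_\Phi(f)\ge\sum_k\psi(k)\,t_k\,a(t_k)\ge\psi(1)\sum_{k:\,t_k\ge1/(4k^2)}t_k\ge\frac{\psi(1)}2,
\]
since $\sum_k1/(4k^2)<1/2$. Theorem~\ref{main} applies with $\varepsilon=\psi(1)/2$, and its bound depends only on $\psi$.

If $\mathrm{Dim}(G;c)>1$, take $d>1$ and $\beta>0$ as in its definition. As observed in \cite{Bas}, testing on singletons gives $\pi(x)\ge\beta^d$ for all $x$. We may therefore use $\psi(k)=\beta^dk^{(d-1)/d}$. \qed

\section{Proof of Theorem~\ref{sharp}}

The first and third examples use hubs attached to long paths, a device taken from \cite{BasC}. The second is a variant of the diamond hierarchical lattice. In parts 2 and 3, $\ks(G)=\infty$ follows from $p_c=1$ by Lemma~\ref{peierls}.

\subsection*{Part 1: the order of the bound}
Let $q:=\gamma/(\gamma-1)\ge2$. Choose $k\ge1$ such that $D:=2^k$ satisfies $1/(1600\varepsilon)<D\le1/(800\varepsilon)$. A \textit{junction} is a clique on $D$ vertices. We define finite graphs $H_0,\dots,H_k$. Each has two junctions, called its left and right \textit{terminals}, and a \textit{hub} adjacent to all vertices of both terminals. The graph $H_0$ contains nothing else. For $1\le i\le k$, put
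\[
R_i:=\big\lceil(2^{-i}D)^{q-1}\big\rceil,\qquad\ell_i:=2^{-i}DR_i+1.
\]
In $H_i$, the terminals are also connected by two otherwise disjoint \textit{chains}. Each chain consists of $\ell_i$ copies of $H_{i-1}$ in series, with consecutive copies sharing a terminal. Mark every $R_i$th of the $\ell_i-1$ shared junctions in each chain, and join the hub of $H_i$ to $2^i$ vertices of each marked junction. To obtain $G$, make the right terminal of $H_k$ the root of an infinite binary tree whose nodes are junctions and whose edges are copies of $H_0$.

Every hub has degree at most $4D$. A terminal vertex of $H_i$ is adjacent to $2^{i+1}-1$ hubs within $H_i$, so junction vertices of $G$ have degree at most $3D$. Hence $c_{\deg}\ge1/(4D)$.

We next bound the capacity. Let $f$ be a test function at $v$, and write $\|\nabla f\|:=(\sum_e|\nabla f(e)|^\gamma)^{1/\gamma}$. Suppose that consecutive vertices among $z_0,\dots,z_L$ are joined by $m$ paths of length two, all $Lm$ paths being edge-disjoint. Averaging over the paths and using H\"older's inequality gives
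\[
|f(z_0)-f(z_L)|\le(2Lm^{1-q})^{1/q}\,\|\nabla f\|.
\]
Start at the hub of a copy of $H_{i-1}$ in a chain. We reach the hub of a copy with a marked terminal using $m=D$ and $L\le R_i\le2(2^{-i}D)^{q-1}$. From there we reach the hub of the enclosing $H_i$ using $m=2^i$ and $L=1$. The total change in $f$ is at most $4\cdot2^{-i/\gamma}\|\nabla f\|\le4\cdot2^{-i/2}\|\nabla f\|$. Summing over $i$, the value of $f$ at any hub inside $H_k$ is within $10\|\nabla f\|$ of its value at the hub of $H_k$ itself.

Allowing for two further edges, we find a vertex $y$ in a junction of the tree with $|f(v)-f(y)|\le12\|\nabla f\|$. The vertex $y$ is the root of a once-subdivided binary tree in $G$. Averaging over its rays gives $f(y)\le(2\sum_{j\ge1}2^{j(1-q)})^{1/q}\|\nabla f\|\le2\|\nabla f\|$. Thus $\|\nabla f\|\ge1/14$, and
\[
\cC_\gamma(v)\ge\frac{1}{4D\cdot14^2}\ge\varepsilon.
\]

It remains to count cutsets. A \textit{separator} of $H_i$ consists of its hub together with, if $i\ge1$, a separator of one copy of $H_{i-1}$ in each chain. It has $2^{i+1}-1$ vertices. By induction, deleting it leaves exactly two components of $H_i$, one containing each terminal, and every deleted vertex has a neighbour in both. So each separator of $H_k$ is a minimal vertex cutset from any fixed vertex of the left terminal to $\infty$. The number $s_i$ of separators of $H_i$ satisfies $s_0=1$ and $s_i=(\ell_is_{i-1})^2$. Since $\ell_i\ge2^{q(k-i)}$,
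\[
\log_2\ks(G)\ge\frac{\log_2s_k}{2^{k+1}}=\sum_{i=1}^k2^{-i}\log_2\ell_i\ge q\sum_{i=1}^\infty2^{-i}(k-i)=q(k-2).
\]
That is, $\ks(G)\ge(D/4)^q\ge(6400\varepsilon)^{-q}$. \qed

\subsection*{Part 2: the integral test}
Since $I(1)=\infty$, the function $a$ is positive on $(0,1]$ and $\sum_ja(4^{-j})=\infty$. For $j\ge-1$, let $W_j$ be the least power of two which is at least $a(1/4)/a(4^{-j-2})$. Then $1=W_{-1}\le W_0\le\cdots$ and $\sum_j1/W_j=\infty$.

Take the vertex set $\mathbb N_0^2$. If $x$ is an odd multiple of $2^j$, join $(x-1,y)$ to $(x,y')$ whenever $\lfloor y/W_j\rfloor=\lfloor y'/W_j\rfloor$, by an edge of conductance $1/(2W_j)$. These conductances are admissible. Let $G$ be the component of $(0,0)$.

Let $f$ be a test function at $v$. Let $(Y_i)_{i\ge0}$ start at $v$ and repeatedly step to a uniformly chosen neighbour in the next column to the right. Put $j(0):=-1$ and $j(i):=\lfloor\log_2i\rfloor$ for $i\ge1$. Any $i\ge1$ consecutive integers include a multiple of $2^{j(i)}$, and dyadic blocks are nested. So $Y_i$ is uniform on a block of at least $W_{j(i)}$ vertices, and the step from $Y_i$ to $Y_{i+1}$ uses any given edge $e$ with probability at most $2c(e)/W_{j(i)}$.

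Set $s_i:=4^{-j(i)-2}$, so that $\sum_is_i=3/8$. Set also $\xi_i:=|f(Y_{i+1})-f(Y_i)|$, so that $\sum_i\xi_i\ge1$. Different steps use disjoint sets of edges, and $\Phi(z)\ge a(s_i)(z-s_i)^+$. Therefore
\[
\cE_\Phi(f)\ge\frac12\sum_{i\ge0}W_{j(i)}\,\EE\,\Phi(\xi_i)\ge\frac{a(1/4)}2\sum_{i\ge0}\EE(\xi_i-s_i)^+\ge\frac5{16}\,a(1/4)>0.
\]

Now fix $p<1$. For $j\ge-1$, let $B_j:=\{(x,y):x<2^{j+1},\ y<W_j\}$. Let $\beta_j$ be the probability that no open path in $B_j$ joins its first and last columns, so that $\beta_{-1}=1-p$. Edges leave $B_j$ only from its last column. Hence $(0,0)$ lies in an infinite open cluster with probability at most $1-\beta_j$.

For $j\ge0$, the left and right halves of $B_j$ each consist of $W_j/W_{j-1}$ disjoint copies of $B_{j-1}$, and the two middle columns are completely joined to each other. So $\beta_j=z_j(2-z_j)$, where $z_j:=\beta_{j-1}^{W_j/W_{j-1}}$. It follows that
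\[
0\ge\frac{\log\beta_j}{W_j}=\log(1-p)+\sum_{i=0}^j\frac{\log(2-z_i)}{W_i}.
\]
As $\sum_i1/W_i=\infty$, this forces $\limsup_jz_j=1$. Since $\beta_j\ge z_j$, the cluster of $(0,0)$ is almost surely finite, and $p_c=1$. \qed

\subsection*{Part 3: vertex isoperimetry}
Since $\psi(k)/k\to0$, for each $L\in\mathbb N$ there is $h(L)\in\mathbb N$ such that
\begin{equation}\label{hL}
\psi(k)\le\max\{h(L),\,k/(5L)\}\qquad\text{for all }k.
\end{equation}
Choose non-decreasing positive integers $L_j\to\infty$ growing so slowly that $h(L_j)=o(\log j)$. Choose integers $0=n_0<n_1<\cdots$ with $n_j\ge2n_{j-1}$ and $2^{n_j-1}\ge h(L_j)$. In the rooted binary tree, replace each vertex in generations $n_{j-1},\dots,n_j-1$ by a descending path of $L_j$ vertices, and let $Z_j$ be the union of these paths. Call the resulting tree $T$. To obtain $G$, add for each $j\ge1$ a set $U_j$ of $h(L_j)$ hubs, each adjacent to all of $Z_j$.

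Let $K$ be finite and non-empty, and let $j$ be the largest index for which $K$ meets $Z_j\cup U_j$. If $K$ misses $U_j$, then $U_j\subseteq\partial^VK$. Otherwise, each of the $2^{n_j-1}$ vertices in the last level of $Z_j$ either lies in $\partial^VK$ or has its children there. In both cases $|\partial^VK|\ge h(L_j)$.

Let $K':=K\cap T$, and let $X\subseteq\partial^VK$ be the set of vertices of $T\setminus K'$ whose parent is in $K'$. A finite rooted forest has at least as many leaves as branching vertices, so at most $|X|$ vertices of $K'$ have two children in $T$. Descending from any vertex of $K'$, we meet one of these or a vertex of $X$ within $L_j-1$ steps. Hence $|K'|\le2L_j|X|$. If $K$ meets $U_i$, then $Z_i\subseteq K'\cup\partial^VK$. As $|U_i|\le|Z_i|$, this gives $|K\setminus K'|\le|K'|+|\partial^VK|$. Altogether $|K|\le5L_j|\partial^VK|$, and \eqref{hL} shows that $|\partial^VK|\ge\psi(|K|)$.

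Now fix $p<1$. Let $E_j$ be the event that $U_j$ is closed and no descending path from the first to the last level of $Z_j$ is open. On $E_j$, the cluster of the root is finite. There are fewer than $2^{n_j}$ such paths, each with at least $L_jn_j/2$ vertices. So for all large $j$,
\[
\PP_p(E_j)\ge(1-p)^{h(L_j)}\Big(1-\big(2p^{L_j/2}\big)^{n_j}\Big)\ge\frac1j.
\]
The events $E_j$ are independent, so almost surely one of them occurs. Thus $p_c=1$. \qed

\subsection*{Part 4: the partial converse}
Let $\Delta$ be the maximum degree, put $M:=\ks(G)\ge1$, and let $f$ be a test function at $v$. For $t\in(0,1)$, choose a minimal vertex cutset $\Pi_t\subseteq\partial^V\{f>t\}$ from $v$ to $\infty$, depending only on the set $\{f>t\}$. Let $\ell(\Pi)$ be the Lebesgue measure of $\{t:\Pi_t=\Pi\}$, so that $\sum_\Pi\ell(\Pi)=1$. Every vertex $x$ satisfies $\sum_{\Pi\ni x}\ell(\Pi)\le\max_{y\sim x}(f(y)-f(x))^+$. Assigning each edge to the endpoint where $f$ is smaller, and using \eqref{super}, we obtain
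\[
\Delta\,\cE_\Phi(f)\ge\sum_x\sum_{\Pi\ni x}\Phi(\ell(\Pi))=\sum_{\Pi:\,\ell(\Pi)>0}\frac{|\Pi|\,\ell(\Pi)}{\log(e/\ell(\Pi))}.
\]
The cutsets with $\ell(\Pi)<(3M)^{-|\Pi|}$ have total measure at most $\sum_{n\ge1}3^{-n}=1/2$. Each of the others contributes at least $\ell(\Pi)/\log(3eM)$ to the last sum. Hence $\cC_\Phi(v)\ge1/(2\Delta\log(3eM))$ for every $v$. \qed

\begin{thebibliography}{LMTT20}

\bibitem[Bas26a]{BasC} J.~Bassil, \emph{Counterexamples to the site-percolation analogues of the Easo--Severo--Tassion cutset theorems}, arXiv:2608.29940.

\bibitem[Bas26b]{Bas} J.~Bassil, \emph{Counting minimal vertex cutsets and a gap at 1 for site percolation on vertex-transitive graphs}, arXiv:2610.08261.

\bibitem[BS96]{BS} I.~Benjamini and O.~Schramm, \emph{Percolation beyond $\mathbb Z^d$, many questions and a few answers}, Electron. Commun. Probab. 1 (1996), 71--82.

\bibitem[CS93]{CS} T.~Coulhon and L.~Saloff-Coste, \emph{Isop\'erim\'etrie pour les groupes et les vari\'et\'es}, Rev. Mat. Iberoam. 9 (1993), 293--314.

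\bibitem[DM11]{DM} M.~DeVos and B.~Mohar, \emph{Small separations in vertex transitive graphs}, arXiv:1110.4885.

\bibitem[EST25]{EST} P.~Easo, F.~Severo and V.~Tassion, \emph{Counting minimal cutsets and $p_c<1$}, Forum Math. Pi 13 (2025), e23.

\bibitem[HP06]{HP} M.~Herbster and M.~Pontil, \emph{Prediction on a graph with a perceptron}, Advances in Neural Information Processing Systems 19 (2006).

\bibitem[HST26]{HST} I.~Hartarsky, F.~Severo and A.~Teixeira, \emph{Weighted isoperimetry implies percolation}, arXiv:2609.07768.

\bibitem[LMTT20]{LMTT} R.~Lyons, A.~Mann, R.~Tessera and M.~Tointon, \emph{Explicit universal minimal constants for polynomial growth of groups}, arXiv:2010.05346.

\bibitem[LP17]{LP} R.~Lyons and Y.~Peres, \emph{Probability on Trees and Networks}, Cambridge University Press, 2017.

\bibitem[PS21]{PS} C.~Panagiotis and F.~Severo, \emph{Gap at 1 for the percolation threshold of Cayley graphs}, arXiv:2111.00555.

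\end{thebibliography}

\end{document}
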